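# Hirzebruch–Zagier classes and Tate–Shafarevich groups over quintic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a rational elliptic curve and $W$ the Asai representation of a totally odd two-dimensional Artin representation of a real quadratic field. Under an irreducibility hypothesis, we show that if $L(E,W,1)\neq0$, then the $W$-part of the Mordell–Weil group vanishes, and so does the $p$-primary $W$-part of the Tate–Shafarevich group for almost all $p$. The remaining primary parts are finite under a condition on the image of Galois. This gives the finiteness of the whole Tate–Shafarevich group over many $S_5$-quintic fields.

## 1. Introduction

For an elliptic curve $E_{/\mathbb Q}$ of analytic rank at most one, the theorem of Gross–Zagier and Kolyvagin [GZ, Ko] has two conclusions: the algebraic and analytic ranks agree, and the Tate–Shafarevich group is finite. Over fields that Heegner points do not reach, the first conclusion has been extended much further than the second.

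In analytic rank zero, Bertolini–Darmon–Rotger [BDR] proved the equality of ranks for twists by odd two-dimensional Artin representations, and Darmon–Rotger [DR] for self-dual tensor products of two of them. Fornea–Jin [FJ] treated Asai representations, and hence $S_5$-quintic fields. Their theorem assumes an integrality conjecture for Hilbert modular surfaces, of which Sangiovanni–Skinner have announced a proof.

These arguments control the image of the Selmer group in the local cohomology at $p$. That suffices for the Mordell–Weil group, which injects there, but it does not bound the Tate–Shafarevich group. For two-dimensional twists, Kings–Loeffler–Zerbes [KLZ] obtained such a bound at suitable ordinary primes. Here we bound the Selmer group in the Asai case. The prime $p$ need not be ordinary, split or unramified.

**The equivariant BSD-conjecture.** Let $W$ be an Artin representation of $\Gamma_{\mathbb Q}$ cutting out a field $H$, and let $\mathsf W$ be a stable lattice over the integers of a number field. Put
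$$r_{\rm alg}(E,W)=\dim\operatorname{Hom}_{G(H/\mathbb Q)}(W,E(H)\otimes\mathbb C),\qquad \operatorname{Sha}(E,W)=\operatorname{Hom}_{G(H/\mathbb Q)}(\mathsf W,\operatorname{Sha}(E/H)).$$
When $L(E,W,1)\ne0$, the conjecture predicts that the rank is zero and that $\operatorname{Sha}(E,W)$ is finite. The choice of lattice does not affect any statement below.

### 1.1. Main results

Let $L$ be a real quadratic field and $\varrho:\Gamma_L\to \mathrm{GL}_2(\mathbb C)$ a totally odd representation whose determinant has trivial tensor induction. Let $W=\mathrm{As}(\varrho)$ be the tensor induction of $\varrho$ to $\Gamma_{\mathbb Q}$.

Let $E_{/\mathbb Q}$ have conductor $N$, and put $\mathcal K=\operatorname{End}(E_{\overline{\mathbb Q}})\otimes\mathbb Q$. Write $\mathcal F_p$ for the maximal pro-$p$ extension of $\mathbb Q(E[p])$ unramified outside $Np\infty$. We call $p$ *accessible* if:

1. $W$ is irreducible as a representation of $\Gamma_{L\mathcal F_p}$;
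2. either $L\not\subset\mathcal F_p$, or $p$ is odd and some element of $\Gamma_{\mathbb Q}\setminus\Gamma_L$ has $1$ or $-1$ as a simple eigenvalue on $E[p]$.

**Theorem A.** *Suppose that $W$ is irreducible on $\Gamma_{L\mathcal K}$ and that $L(E,W,1)\neq0$. Then:*

* (i) *$r_{\rm alg}(E,W)=0$;*
* (ii) *$\operatorname{Sha}(E,W)[p^\infty]=0$ for all but finitely many $p$;*
* (iii) *$\operatorname{Sha}(E,W)[p^\infty]$ is finite for every accessible $p$.*

*In particular, $\operatorname{Sha}(E,W)$ is finite if every prime is accessible.*

**Remark 1.1.** There is no condition on the conductors, and no conjecture is assumed. Part (i) contains [FJ, Theorem A]. Indeed, there $\varrho$ is icosahedral and some split prime has four distinct Frobenius eigenvalues on $W$. So $\varrho$ is not a twist of its conjugate, and $W$ is irreducible on $\Gamma_{L\mathcal K}$.

**Corollary 1.2.** *Let $K$ be an $S_5$-quintic field with exactly one real place, and $L$ the quadratic subfield of its Galois closure. Suppose that $r_{\rm an}(E/K)=r_{\rm an}(E/\mathbb Q)$. Then $r_{\rm alg}(E/K)=r_{\rm alg}(E/\mathbb Q)$, and*
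$$\operatorname{Sha}(E/\mathbb Q)\longrightarrow\operatorname{Sha}(E/K)$$
*is an isomorphism on $p$-primary parts for almost all $p$.*

*Suppose also that $L$ is ramified either at two primes of good reduction for $E$, or at one prime greater than $5$ of good ordinary reduction. Then this map has finite kernel and cokernel. If moreover $r_{\rm an}(E/K)\le1$, then $\operatorname{Sha}(E/K)$ is finite.*

### 1.2. Overview of the proof

We use the level raising method of Bertolini–Darmon [BD], in the geometric form given by Liu [Li]. At a prime $\ell$ inert in $L$, a Shimura curve ramified at $\ell$ lies on a Shimura surface which does not depend on $\ell$. Its Abel–Jacobi class is computed through the Tate classes of the surface modulo $\ell$. Liu works in weight two, and three further steps are needed in weight one.

**A $p$-adic transfer.** Following an idea of Serre and Howe [Ho], we evaluate the weight one form of $\varrho$ at points with supersingular reduction at $p$. This gives a $p$-adic eigenform $\phi$ on a definite quaternion algebra, whose diagonal restriction detects $L(E,W,1)$. Integration on Lubin–Tate towers shows that $\phi$ has a preimage under each lowering operator (Section 3).

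**The local property at $p$.** Tate classes turn $\phi$ into a copy of $W$ in completed cohomology, and so into Hirzebruch–Zagier classes (Sections 4 and 5). Using the Sen theory of Pan [Pa] and Rodríguez Camargo [RC], we show that the obstruction to these classes being Hodge–Tate factors through Cayley's differential operator. The two preimages of $\phi$ make it vanish (Section 6).

**Congruences.** The classes take values in a large Hecke module. A density argument and the vanishing of the adjoint Selmer group of $E$ show that they come from its $E$-eigenspace (Section 7). This step loses nothing for large $p$.

### 1.3. On the hypotheses

We do not prove finiteness at inaccessible primes, which are finite in number (Lemma 8.1). Some condition like (2) is inherent in level raising at inert primes. If $N$ is prime to the discriminant of $L$, as in [FJ], then (2) can fail only when $L=\mathbb Q(\sqrt p)$.

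## 2. Review of quaternionic Shimura varieties

We keep the hypotheses of Theorem A. Fix an accessible prime $p$, an embedding $\overline{\mathbb Q}\subset C=\mathbb C_p$, and the ring of integers $O$ of a large finite extension of $\mathbb Q_p$. Put $\Lambda_n=O/p^n$ and $T=T_pE\otimes O$, and let $\chi$ be the cyclotomic character. Frobenius elements are arithmetic, and cohomology of varieties is geometric unless a base is indicated.

A *constant* is a non-zero element of $O$ which is a unit for almost all $p$, and whose valuation is independent of the auxiliary primes, exponents and Selmer classes occurring below.

**Lemma 2.1.** *There are $\sigma\in\Gamma_{\mathbb Q}\setminus\Gamma_L$ and $\epsilon=\pm1$ with the following properties.*

* (a) *$\chi(\sigma)-1$ is a constant. The eigenvalues of $\sigma$ are $\epsilon,\epsilon\chi(\sigma)$ in every two-dimensional representation of $G(\mathcal F_p/\mathbb Q)$ with determinant $\chi$ and the same residual semisimplification as $T$.*
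* (b) *The eigenvalues of $\sigma$ on $W$ are $1,-1,\alpha,\alpha^{-1}$, with $\alpha\ne\pm1$.*

*Proof.* If $L\not\subset\mathcal F_p$, which holds for almost all $p$, take $\sigma$ equal to complex conjugation on $\mathcal F_p$. Otherwise take the prime-to-$p$ part of the element in (2). This gives (a).

Every element outside $\Gamma_L$ has eigenvalues $1,-1,\alpha^{\pm1}$ on $W$. If the whole coset $\sigma\Gamma_{L\mathcal F_p}$ acted by involutions, then $\Gamma_{L\mathcal F_p}$ would have abelian image, contradicting (1). So we can modify $\sigma$ within this coset to obtain (b). ∎

Put $e_\sigma=\sigma-\epsilon\chi(\sigma)$. Let $w_0$ span the $\epsilon$-eigenline of $\sigma$ on $W$, and from now on take $\mathsf W=O[\Gamma_{\mathbb Q}]w_0$.

Given $d\times d$ matrices $\gamma_1,\dots,\gamma_{d^2}$, let $\delta$ be the determinant and $(c_{rs})$ the adjugate of $(\operatorname{tr}\gamma_r\gamma_s)$. Put $\gamma_r^*=\sum_s c_{rs}\gamma_s$. For every matrix $y$,
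$$\delta\, y=\sum_r\operatorname{tr}(y\gamma_r^*)\gamma_r,\qquad \delta\operatorname{tr}(y)=\sum_r\gamma_r\,y\,\gamma_r^*.\tag{2.1}$$
When $\delta\neq0$ these are the usual formulas for dual bases, so they hold identically.

### 2.1. The period

By [PS], $\varrho$ comes from a cuspidal representation $\pi_\varrho$ of parallel weight one.

**Proposition 2.2.** *There are an indefinite quaternion algebra $B_{/\mathbb Q}$, split outside $N$, and a holomorphic weight one form $\mathsf g$ on $(B\otimes L)^\times$, defined over $\overline{\mathbb Q}$ and belonging to the transfer of $\pi_\varrho$, with the following property. The restriction of $\mathsf g$ to the Shimura curve of $B$, traced down to a level maximal outside $N$, has a non-zero $E$-isotypic component.*

*Proof.* By [Ic] and [PSP, Theorem 1.1], the non-vanishing of $L(E,W,1)$ implies that the trilinear period is non-zero for some $B$. This algebra is split at infinity, because weight one is not in the discrete series. It is split outside $N$ because $\pi_E$ transfers to it.

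The unique archimedean trilinear form is non-zero on the vectors of weights $(1,1,-2)$. By invariance and irreducibility, the finite component of the test vector in $\pi_E$ can be any non-zero vector. We take it spherical outside $N$. ∎

The pair $(B,\mathsf g)$ does not depend on $p$.

### 2.2. The towers

Let $D$ be the definite algebra obtained from $B$ by changing the invariants at $p$ and $\infty$. Write $D_L=D\otimes L$ and
$$\mathbb H=(D\otimes\mathbb A_f)^\times/\mathbb A_f^\times\ \subset\ \mathbb G=(D_L\otimes\mathbb A_f)^\times/\mathbb A_f^\times .$$

Choose $\eta:\Gamma_L\to O^\times$ with tensor induction $\chi$. It exists because $\chi$ is a square up to a character of finite order, and the transfer $\Gamma_{\mathbb Q}^{\rm ab}\to\Gamma_L^{\rm ab}$ is injective. Let $U^p\subset\mathbb G^p$ be the kernel of $\eta\circ\mathrm{Nrd}$ on the tame level of $\mathsf g$. Passing to this kernel does not change the intersection with $\mathbb H^p$.

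Let $\Sigma$ consist of the primes dividing $2Np$, those ramified in $H$, and those where $U^p$ is not hyperspecial. Let $U_0\supset U_1\supset\cdots$ be sufficiently small principal congruence subgroups of $\mathbb G_p$, and put $U_m'=U_m\cap\mathbb H_p$.

**Definite forms over $L$.** Let $\mathcal A$ be the module of continuous $O$-valued functions on $D_L^\times\backslash\mathbb G/U^p$. The centre acts on it through a finite group, because $L$ has a unit of infinite order. So $\mathcal A$ is a finite sum of copies of the continuous functions on the image of $U_0$ in the adjoint group.

The completed Hecke algebra $\mathbb T_L$ of $\mathcal A$ interpolates the traces of the representations $\rho_a$ attached to eigenforms $a$. It therefore interpolates those of $W_a=\mathrm{As}(\rho_a)(-1)$. Let $\mathcal A[\varrho]$ be the eigenspace with $\rho_a=\varrho\otimes\eta$, so that $W_a=W$ there. Choosing sixteen elements of $\Gamma_L$ that span $\operatorname{End}W$, we get from (2.1) an element $\delta_L\in\mathbb T_L$ which acts on $\mathcal A[\varrho]$ by a constant.

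**Definite forms over $\mathbb Q$.** Enlarge $U^p\cap\mathbb H^p$ to a tame level maximal outside $N$. Let $\mathcal B$ be the module of continuous functions on $D^\times\backslash\mathbb H$ of this tame level, localized at the maximal ideal of $E[p]$. Write $\operatorname{res}:\mathcal A\to\mathcal B$ for restriction followed by trace and localization.

The completed Hecke algebra $\mathbb T$ of $\mathcal B$ is a complete noetherian local ring. It is generated by a pseudo-character $\operatorname{tr}:G(\mathcal F_p/\mathbb Q)\to\mathbb T$ of determinant $\chi$. Let $I$ be the ideal of $E$; Proposition 3.1 will show that $\mathbb T/I=O$. We call $u\in\mathbb T$ *harmless* if $u\bmod I$ is a constant.

Choose four Galois elements spanning $\operatorname{End}(V_pE)$, and spanning $\operatorname{End}(E[p])$ when $p$ is large. They give a harmless element $\delta\in\mathbb T$.

**Surfaces and curves.** Let $S_m$ be the Shimura surface of level $U^pU_m$ for the totally indefinite algebra over $L$ with the same finite ramification as $D_L$.

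For $\ell\notin\Sigma$ inert in $L$, change the invariants of $D$ at $\ell$ and $\infty$. The base change of this algebra to $L$ is the one defining $S_m$. We obtain compact Shimura curves and maps
$$X_{\ell,m}\longleftarrow X'_{\ell,m}\xrightarrow{\ \zeta\ }S_m .$$
Here $X'_{\ell,m}$ has the level induced from $S_m$, and $X_{\ell,m}$ has the enlarged tame level. Both have maximal level at $\ell$. We again write $\operatorname{res}$ for $\zeta^*$ followed by the trace.

By Skolem–Noether, these towers depend only on the adelic algebras, up to isomorphisms which are unique modulo the centre. The centre acts on $\mathcal A[\varrho]$ by roots of unity, and we ignore such factors.

For two inert primes $\ell,\ell'$, let $D^{\ell\ell'}$ be obtained from $D$ by changing the invariants at both. Any adelic isomorphism $D^{\ell\ell'}\otimes L\cong D_L$ which is the identity away from $\ell\ell'$ gives a map of Shimura sets. We call the pull-back of $a\in\mathcal A$ along such a map a *restriction of $a$ to $D^{\ell\ell'}$*.

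### 2.3. Reduction at inert primes

**Proposition 2.3.** *Let $\ell\notin\Sigma$ be inert in $L$.*

(a) *$S_m$ has a smooth model at $\ell$ with a normal crossings compactification. Its supersingular locus consists of two families of lines, $Z_d$ and $\mathrm{Fr}_\ell Z_d$, indexed Hecke-equivariantly by the Shimura set of $D_L$. The element $\mathrm{Fr}_\ell^2$ acts trivially on the dual graph, and the intersection matrix is*
$$\begin{pmatrix}-2\ell&T_\ell\\T_\ell&-2\ell\end{pmatrix}.$$

(b) *$X_{\ell,m}$ and $X'_{\ell,m}$ have regular semistable models. Their special fibres consist of two families of lines indexed by Shimura sets of $D$, with intersection matrix*
$$\begin{pmatrix}-\ell-1&T_\ell\\T_\ell&-\ell-1\end{pmatrix}.$$
*Frobenius acts on the dual graph as the Atkin–Lehner involution $\mathrm{AL}$, which exchanges the two families. The map $\zeta$ sends lines isomorphically to lines, through the natural map of Shimura sets.*

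(c) *Modulo another inert prime $\ell'\notin\Sigma$, the pull-back of $\sum a(d)Z_d$ to $X'_{\ell,m}$ is supported on the supersingular points. As a function on these points, it is a linear combination of restrictions of $a$ to $D^{\ell\ell'}$. The same holds for the second family.*

These are standard consequences of $\ell$-adic uniformization [RZ]. The lines in the Rapoport–Zink space of the surface form the tree of $\mathrm{PGL}_2(L_\ell)$. Drinfeld's space embeds as the subtree of $\mathrm{PGL}_2(\mathbb Q_\ell)$, and the Lubin–Tate disc embeds at a crossing point. See [TX, Examples 1.4 and 1.8] for (a), and [KR, Li] for the maps $\zeta$.

Fix an inert prime $q\notin\Sigma$ and put
$$t=T_q^2-(q+1)^2\in\mathbb T,\qquad t_L=T_q^2-(q^2+1)^2\in\mathbb T_L .$$
Their eigenvalues on $E$ and on $\mathcal A[\varrho]$ are non-zero. For large $p$ we choose $q$ so that $\mathrm{Fr}_q=2$ on $E[p]$, and then these eigenvalues are constants. Both operators kill one-dimensional automorphic representations, and $t$ kills $H^0(X_{\ell,m},\Lambda_n)$.

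**Lemma 2.4.** *The operator $t_L$ kills $H^1(S_m,\Lambda_n)$, and hence the torsion of $H^2(S_m,O)$. The operator $t$ kills $\operatorname{res}H^1(S_m,\Lambda_n)$ for $\ell\neq q$.*

*Proof.* Work modulo $q$, with Frobenius morphism $\Phi$. The supersingular locus is the zero set of the Hasse invariant. It is ample on the minimal compactification and misses the boundary. Its preimage in any connected finite étale cover is therefore connected. So $H^1$ injects into the cohomology of the dual graph, and $\Phi^2=1$ on it.

Also, $H^1$ injects into the cohomology of the ordinary locus, where $T_q=\Phi+{}^t\Phi$. Thus $T_q=(1+q^2)\Phi$ on $H^1$. On its image in the curve, the Eichler–Shimura relation gives $T_q=(1+q)\Phi$ in the same way. ∎

## 3. A $p$-adic transfer in weight one

Let $\mathfrak h=\operatorname{Lie}\mathbb H_p$. Over $O[1/p]$, the Lie algebra acting on the locally analytic vectors $\mathcal A^{\rm la}\subset\mathcal A[1/p]$ is $\mathfrak h\times\mathfrak h$. Subscripts $1,2$ refer to the two factors.

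**Proposition 3.1.** *There are an $\mathfrak{sl}_2$-triple $(\mathsf e,\mathsf h,\mathsf f)$ in $\mathfrak h\otimes O$ and a locally analytic $\phi\in\mathcal A[\varrho]$ with the following properties.*

* (a) *For $i=1,2$ we have $\mathsf e_i\phi=0$ and $\phi=\mathsf f_i\psi_i$, where $\psi_i\in\mathcal A[\varrho]^{\rm la}$ and $\mathsf h_i\psi_i=\psi_i$.*
* (b) *Every restriction of $\phi$ to $D^{\ell\ell'}$ generates a quotient of a Hecke module of classical weight two cuspforms with trivial character. The $p$-part of their level divides $p^\mu$, where $\mu$ is independent of $\ell,\ell'$ and is zero for almost all $p$.*
* (c) *There are $t_E\in\mathbb T$ and a point $d_0$ such that $I\,t_E\operatorname{res}\phi=0$ and $(t_E\operatorname{res}\phi)(d_0)$ is a constant.*

*Proof.* **Evaluation.** Let $\mathcal M$ be the basic Rapoport–Zink tower over $C$ for $(B\otimes L_p)^\times$. It has a commuting continuous action of $(D\otimes L_p)^\times$. Its period map $z=(z_1,z_2)$ to the flag variety $\mathbb P^1\times\mathbb P^1$ of the latter group is étale at finite level. The tower $\mathcal M'$ for $B_p^\times$ maps to $\mathcal M$ and lies over the diagonal.

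Uniformization gives a Hecke-equivariant map $\Psi(d,y)$ from the product of the profinite Shimura set of $D_L^\times$ and $\mathcal M$ to the Shimura tower of $B\otimes L$. It satisfies $\Psi(dk,y)=\Psi(d,ky)$ for $k\in(D\otimes L_p)^\times$, and it is compatible with the uniformization of the Shimura curves of $B$ and $B^{\ell\ell'}$. See [RZ, Chapter 6], and [DHKZ] for arbitrary $p$ and for functoriality.

Regard $\mathsf g$ as a vector in $\pi_\varrho\otimes|\mathrm{Nrd}|^{1/2}$. It is then a section of an algebraic line bundle $\omega$, and $\Psi^*\omega=z^*\mathcal O(-1,-1)$. The formula
$$\phi_y(d)=\eta(\mathrm{Nrd}\,d)\,\mathsf g(\Psi(d,y))$$
defines an analytic section $y\mapsto\phi_y$ of $\mathcal A[\varrho]\,\widehat\otimes\, z^*\mathcal O(-1,-1)$. Invariance under $\mathbb A_f^\times$ holds away from $p$ by the choice of $\eta$, and then everywhere by continuity.

Since $z$ is étale, a small open subgroup of $(D\otimes L_p)^\times$ acts analytically on the sections over any quasi-compact open at finite level. Applying a continuous functional on such sections to $y\mapsto\phi_y$ therefore gives a locally analytic vector.

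**Choice of a point.** For $y\in\mathcal M'$, a restriction of $\phi_y$ to $D^{\ell\ell'}$ is obtained by the same evaluation from the restriction of $\mathsf g$ to the curve of $B^{\ell\ell'}$. That is a classical weight two cuspform of fixed level at $p$, which proves (b).

Likewise, for a suitable $t_E$, the function $t_E\operatorname{res}\phi_y$ is the evaluation of a non-zero $E$-isotypic form $\mathsf f_E$, by Proposition 2.2. Uniformization is étale and meets every component of the curve. So this function is non-zero for $y$ in a non-empty open subset of $\mathcal M'$. Choose $y_0$ there with $z_1(y_0)$ algebraic over $\mathbb Q_p$ of degree greater than two. Let $\phi$ be an integral multiple of $\phi_{y_0}$. This gives (c), apart from the assertion for almost all $p$.

For almost all $p$, the form $\mathsf g$ is integral on the smooth model, and $\mathsf f_E$, which may be taken independent of $p$, is non-zero modulo the maximal ideal. Trivialize $\omega$ at $y_0$ integrally. All the points $\Psi(d,y_0)$ have the same $p$-divisible group, so $\phi=\phi_{y_0}$ is integral. The reduction of $t_E\operatorname{res}\phi$ lists the values of $\mathsf f_E$ at the supersingular points. These do not all vanish when $p>3$, because the Hasse invariant has simple zeros and weight $p-1>2$. This proves (c).

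**Integration.** Choose the triple so that $z_1(y_0)$ is the Borel subalgebra $\langle\mathsf h,\mathsf e\rangle$. Use $\exp(z\mathsf f)$ to define a coordinate on the big cell and to trivialize $\mathcal O(-1)$ there. Equivariance gives $\mathsf e_i\phi=0$ and
$$\frac{\partial\phi_y}{\partial z_i}=\mathsf f_i\phi_y,\qquad(\mathsf h_i+2z_i\mathsf f_i)\phi_y=-\phi_y.\tag{3.1}$$

We construct $\psi_1$; the other case is symmetric. Let $\mathfrak p$ be the prime of $L$ belonging to the first factor, and consider the curve $\{z_2=0\}\subset\mathcal M$.

If $p$ splits, this curve is a union of Lubin–Tate or Drinfeld towers. If $p$ does not split, $\mathcal M$ classifies trivialized modifications of $\mathcal O(1)^2$ at two points of the Fargues–Fontaine curve of $L_p$ [SW]. The line $z_2=0$ is not $L_p$-rational, so the modification along it is $\mathcal O(1/2)$. The curve is then the Lubin–Tate tower of $L_p$.

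In each case, the elements $b\in(B\otimes L_{\mathfrak p})^\times$ of reduced norm one preserve connected components. This is Strauch's theorem [St], together with the duality of the two towers [SW].

The component at $\mathfrak p$ of the representation containing $\mathsf g$ is irreducible of dimension greater than one. Indeed, $\varrho$ has finite image, so $\pi_{\varrho,\mathfrak p}$ is not special. Hence $\mathsf g$ is a finite sum of vectors $(b-1)\mathsf g'$ with $\mathrm{Nrd}\,b=1$. By linearity, we need only treat $\phi'_{y_1}-\phi'_{y_0}$, where $\phi'$ is attached to $\mathsf g'$ and $y_1=y_0b$.

At a finite level fixing $\mathsf g'$, choose a relatively compact connected wide open curve $\mathcal V\subset\{z_2=0,\ z_1\ne\infty\}$ containing $y_0$ and $y_1$. Its de Rham cohomology is finite-dimensional [Co], so $d/dz_1$ has closed image on $\mathcal O(\mathcal V)$. By the open mapping and Hahn–Banach theorems, there is a continuous functional $\int$ on $\mathcal O(\mathcal V)$ with
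$$\textstyle\int dF/dz_1=F(y_1)-F(y_0).$$
Put $\psi=\int\phi'_y$. By (3.1), $\mathsf f_1\psi=\phi'_{y_1}-\phi'_{y_0}$. Since $z_1(y_0)=z_1(y_1)=0$, also
$$\mathsf h_1\psi=\int\Big(\phi'_y-2\frac{d}{dz_1}(z_1\phi'_y)\Big)=\psi .$$
This proves (a).

So far the coefficients lie in $C$. Apply an $O$-linear map $O_C\to O$ that is non-zero on the value in (c), and that sends this value to $1$ when it is a unit. All three properties are preserved. ∎

## 4. Tate classes in completed cohomology

Let $P=\varprojlim_n\varinjlim_m H^2(S_m,\Lambda_n(1))$. By Lemma 2.4, its torsion is killed by $t_L$.

A *marked prime* is a prime $\ell\notin\Sigma\cup\{q\}$ together with a Frobenius element that agrees with $\sigma$ on $H$. It is inert in $L$. For a marked prime, define $\iota_\ell:\mathcal A\to P$ and $\iota_\ell^\vee:P\to\mathcal A$ by completing the maps
$$\iota_\ell(a)=(1+\epsilon\mathrm{Fr}_\ell)\sum_da(d)[Z_d],\qquad \iota_\ell^\vee(y)(d)=y\cdot(1+\epsilon\mathrm{Fr}_\ell)Z_d .$$
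By Proposition 2.3, $\iota_\ell^\vee\iota_\ell=n_\ell:=2(\epsilon T_\ell-2\ell)$. This acts on $\mathcal A[\varrho]$ by the constant $2\ell(\epsilon\alpha+\epsilon\alpha^{-1}-2)$.

For $\pi$ cuspidal of weight two, the $\pi$-multiplicity space in $H^2(S_m)(1)$ has semisimplification $W_\pi$ [BL, Re].

**Lemma 4.1.** *Let $a\in\mathcal A$ be an eigenform with $\delta_Lt_La\ne0$. The Galois representation generated by $\iota_\ell a$ in $P[1/p]$ is a sum of copies of $W_a$.*

*Proof.* For $a\in t_L^2\mathcal A$ and $\gamma,\gamma'\in\Gamma_{\mathbb Q}$ we have
$$\gamma\gamma'\iota_\ell(\delta_La)=\sum_r\gamma_r\gamma'\iota_\ell\big(\operatorname{tr}(\gamma\gamma_r^*)\,a\big),$$
where the traces are those of the $W_\pi$, regarded as elements of $\mathbb T_L$. At finite level this follows from (2.1): one factor $t_L$ removes the one-dimensional representations, and the other removes torsion. The general case follows by continuity.

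For an eigenform as in the statement, $W_a$ is absolutely irreducible, and the identity says that the group algebra acts through $\operatorname{End}W_a$. ∎

The class $\iota_\ell\phi$ is an $\epsilon$-eigenvector of $\mathrm{Fr}_\ell$, and $\epsilon$ is a simple eigenvalue on $W$. Replace $\phi$ by $t_L\phi$ to remove torsion. We obtain a Galois-equivariant injection
$$x_\ell:\mathsf W\longrightarrow P,\qquad x_\ell(w_0)=\iota_\ell\phi .$$
Call $\ell$ and $\ell'$ *equivalent* if $x_{\ell'}\in O^\times x_\ell$. The class of $\ell$ does not depend on its marking, since conjugating the Frobenius by $\gamma$ replaces $\iota_\ell$ by $\gamma\iota_\ell$.

**Proposition 4.2.** *There are only finitely many equivalence classes.*

*Proof.* Fix a marked prime $\ell_0$, write $\iota_0,n_0$ for its operators, and put $c_\ell=\iota_0^\vee\iota_\ell$. By strong multiplicity one, $c_\ell$ acts by a scalar $c_\ell(\pi)$ on each classical constituent $\pi$. So the $c_\ell$ commute with one another, with $\mathbb T_L$, and with $U_0$.

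Let $\beta(X)$ be the characteristic polynomial of $\mathrm{Fr}_{\ell_0}$ on $W_\pi$ divided by $X-\epsilon$. Its coefficients lie in $\mathbb T_L$. If $n_0(\pi)\neq0$, the eigenvalue $\epsilon$ is simple, so $\beta(\mathrm{Fr}_{\ell_0})$ maps the $\pi$-part into the image of $\iota_0$. Therefore
$$(\iota_0\iota_0^\vee-n_0)\,n_0\,\beta(\mathrm{Fr}_{\ell_0})\,\iota_\ell\, t_L^2=0$$
at finite level, and hence on $\mathcal A$. On $\mathcal A[\varrho][1/p]$ this gives
$$\iota_0c_\ell=n_0\iota_\ell,\qquad\text{and so}\qquad(\iota_\ell^\vee\iota_0)\,c_\ell=n_0n_\ell.\tag{4.1}$$

The operator $\iota_\ell^\vee\iota_0$ is the transpose of $c_\ell$, so it acts on $\pi$ by $c_\ell(\pi^\vee)$. Suppose that $\pi$ has the same central character $\upsilon$ as $\mathcal A[\varrho]$. Then $\pi^\vee=\pi\otimes\upsilon^{-1}\circ\mathrm{Nrd}$.

Since $\upsilon$ is trivial on $\mathbb A_f^\times$, it defines a Galois-invariant function on the components of the tower of surfaces. Each $\iota_\ell$ commutes with multiplication by this function, up to a value of $\upsilon$. Hence $\iota_\ell^\vee\iota_0=\xi_\ell c_\ell$ on $\mathcal A[\varrho]$, for some value $\xi_\ell$ of $\upsilon$.

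Enlarge $O$ once, so that all the units $\xi_\ell^{-1}\ell/\ell_0$ are squares. By (4.1), on $\mathcal A[\varrho][1/p]$ we have $c_\ell\in O^\times n_0\,\varepsilon_\ell$ for an involution $\varepsilon_\ell$, and $\iota_\ell\phi\in O^\times\iota_0\varepsilon_\ell\phi$.

The $\varepsilon_\ell$ are commuting automorphisms of an admissible Banach representation of $U_0$. Its dual is noetherian, so it has no infinite family of non-zero orthogonal idempotent endomorphisms. The set of involutions $\varepsilon_\ell$ is therefore finite. ∎

## 5. Hirzebruch–Zagier classes

### 5.1. Construction

Let $\ell$ be marked. Let $J_m=\operatorname{Pic}^0X_{\ell,m}$, with torsion points always tensored with $O$, and put $Q_\ell=\varprojlim_n\varinjlim_mJ_m[p^n]$.

The completed $H^2$ of a tower of curves vanishes. So the completed relative cohomology $H^2(S,X'_\ell)(1)$ is an extension of $P$ by the cokernel of $\zeta^*$ on completed $H^1(1)$. By Lemma 2.4 we can push this extension out along $t^3$ times the trace. We obtain
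$$0\longrightarrow Q_\ell\longrightarrow\mathcal E_\ell\longrightarrow P\longrightarrow0,\tag{5.1}$$
an extension of $\Gamma_{\mathbb Q}\times U_0'$-modules unramified outside $\Sigma\cup\{\ell\}$.

**Lemma 5.1.**

* (a) *The kernel and cokernel of $J_m[p^n]\to(Q_\ell/p^n)^{U'_m}$ are killed by $t$. The target lies in the image of $J_{m'}[p^n]$ for some $m'$ independent of $\ell$.*
* (b) *The sequence (5.1) has a $U_0'$-equivariant splitting $\mathsf s$.*

*Proof.* Let $H^0$ be the degree zero cohomology of the tower with coefficients in $\Lambda_n(1)$. It is killed by $t$ and fixed by $U_0'$. By Hochschild–Serre, the kernel and cokernel in (a) embed in $H^1(U_m',H^0)$ and $H^2(U_m',H^0)$. Restriction to a deep enough $U'_{m'}$ kills the finite group $H^2(U_m',\Lambda_n)$. This proves (a).

Let $V$ be a smooth $\Lambda_n[U_0']$-module. The same spectral sequence places $\operatorname{Ext}^1(V,Q_\ell/p^n)$ between a subquotient of $H^2(X_{\ell,0},V^\vee(1))$ and $\operatorname{Ext}^3(V,H^0)$. Both are killed by $t$, the first by Poincaré duality. So $t^2$ kills $\operatorname{Ext}^1(V,Q_\ell/p^n)$.

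It follows that the analogue of (5.1) with coefficients in $\Lambda_n$ splits, and so does its pull-back $\mathcal E_\ell/p^nQ_\ell\to P$. The splittings of the latter form a torsor under $\operatorname{Hom}_{U_0'}(P,Q_\ell/p^n)$. This group is compact for pointwise convergence, because $Q_\ell/p^n$ is admissible. Hence there is a compatible system of splittings. ∎

Put $\Omega=\mathsf h(\mathsf h+2)/4+\mathsf f\mathsf e$. Since $\mathsf e\phi=0$ and $\mathsf h\phi=-2\phi$, we have $\Omega\phi=0$. Shrink $U_0$ so that the orbit map of $\phi$ on $U'_0\cong\mathbb Z_p^3$ is a power series with integral coefficients tending to zero. Let $Q_\ell^\circ\subset Q_\ell$ consist of the vectors which have this property and are killed by $\Omega$. It is $p$-adically complete and torsion-free.

Modulo $p^n$, an open subgroup acts trivially on such power series (compare [Pa, §2]). So there is $m=m(n)$, independent of $\ell$, for which the coefficients give a Galois-equivariant embedding
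$$Q_\ell^\circ/p^n\hookrightarrow\bigoplus Q_{\ell,n},\qquad Q_{\ell,n}:=(Q_\ell/p^n)^{U'_m}.\tag{5.2}$$
We take $m(n)$ so large that $\phi\bmod p^n$ comes from a level over which each component of $X'_{\ell,m}$ has degree divisible by $p^n$.

**Definition 5.2.** The *Hirzebruch–Zagier cocycle* is
$$\kappa_\ell(\gamma)(w)=\gamma\,\mathsf s x_\ell(\gamma^{-1}w)-\mathsf sx_\ell(w),\qquad \gamma\in\Gamma_{\mathbb Q},\ w\in\mathsf W .$$

Each value is the image of $\phi$ under a $U_0'$-equivariant map $\mathcal A\to Q_\ell$, so it lies in $Q^\circ_\ell$. Thus $\mathcal E_\ell^\circ=Q_\ell^\circ\oplus\mathsf sx_\ell(\mathsf W)$ is Galois stable. It is the extension of $\mathsf W$ by $Q_\ell^\circ$ with class $\kappa_\ell$.

We use the usual description of Abel–Jacobi classes by extensions [Ja, §9]. Suppose that $\Gamma_k$ fixes $w$, and that $x_\ell(w)\bmod p^n$ comes from an absolute class $y\in H^2(S_{m,k},\Lambda_n(1))$ of degree zero on $X'_{\ell,m}$. Then
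$$[\kappa_\ell(\cdot)(w)]=\pm t^3\,\mathrm{AJ}(\operatorname{res}y)\quad\text{in }H^1(k,Q_{\ell,n}).\tag{5.3}$$
Indeed, $\mathsf sx_\ell(w)$ and a lift coming from the relative cohomology at level $m$ are both $U'_m$-invariant modulo $p^n$. So they differ by an element of $Q_{\ell,n}$.

### 5.2. Reciprocity laws

Let $M_n=(\mathcal B/p^n)^{U'_m}$, a finite free $\Lambda_n$-module. Choose a finite Galois extension $F_n/\mathbb Q$ with $\mathbb Q(E[p^n])\subset F_n\subset\mathcal F_p$, such that the action of $\operatorname{tr}(\gamma)$ on $M_n$ depends only on $\gamma|_{F_n}$. A marked prime is *$n$-admissible* if $\mathrm{Fr}_\ell=\sigma$ on $F_n$. Let $\tau_\ell$ lift a generator of tame inertia.

Take $\mu\ge v_p(N)$ in Proposition 3.1(b). Call an open ideal $\mathfrak b\subset\mathbb T$ *classical* if $\mathbb T/\mathfrak b$ is a quotient of the Hecke algebra of $S_2(\Gamma_0(Mp^\mu))$ for some $M$ prime to $p$, compatibly with almost all $T_v$. Let $\mathfrak J\subset I$ be the intersection of the classical ideals.

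**Proposition 5.3.** *Let $\ell$ be $n$-admissible. There is a Galois- and Hecke-equivariant map*
$$R:Q_{\ell,n}\longrightarrow\operatorname{Maps}(G(F_n/\mathbb Q),M_n)$$
*such that $\kappa=R\circ\kappa_\ell$ has the following properties.*

* (a) *$e_\sigma\circ\kappa(\tau_\ell)=0$, and $\kappa(\tau_\ell)(w_0)(1)=u\operatorname{res}\phi$ with $u$ harmless.*
* (b) *If $\ell'\ne\ell$ is $n$-admissible and equivalent to $\ell$, then $\mathfrak J\,e_\sigma\,\kappa(\mathrm{Fr}_{\ell'}^2)(w_0)=0$.*

*Moreover, (2.1) and $(\sigma-\epsilon)e_\sigma=0$ hold on the image of $R$.*

*Proof.* Let $\mathcal X$ be the character group and $\mathcal C$ the component group of $J_m$ at $\ell$. The reduction is purely toric, so there is an exact sequence
$$0\to\mathcal C\otimes\Lambda_n\to H^1(\mathrm I_\ell,J_m[p^n])\to\mathcal X\otimes\Lambda_n(-1)\to0 .$$
The first map is the Kummer map. Under evaluation at $\tau_\ell$, its image corresponds to the toric part of $J_m[p^n]$. The operator $\ell\,\mathrm{AL}\,\mathrm{Fr}_\ell-1$ kills the quotient and equals $\ell-1$ on the submodule.

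The group $\mathcal C$ consists of the multidegrees $(a_0,a_1)$ of degree zero, modulo the intersection matrix. By Lemma 2.1, $T_\ell=\epsilon(\ell+1)$ on $M_n$. So $(a_0,a_1)\mapsto a_0+\epsilon a_1$ induces a map $\mathcal C\otimes\Lambda_n\to M_n$.

Send $y\in J_m[p^n]$ to the class of the cocycle $\tau_\ell\mapsto y$, and then apply these two maps. This gives a Hecke-equivariant map $J_m[p^n]\to M_n$. By Lemma 5.1(a), $t^2$ times it factors through a Hecke-equivariant map $r:Q_{\ell,n}\to M_n$ with $r\circ\mathrm{AL}=\epsilon r$. Put
$$R(y)(\gamma)=\delta\,r(\gamma y).$$
The identities (2.1) and the Cayley–Hamilton identity hold on the Tate modules of the $J_m$, with traces in their Hecke algebras. By Chebotarev's theorem, $r$ carries those traces to the traces in $\mathbb T$. Hence $R(y)(\gamma)$ depends only on $\gamma|_{F_n}$, and the last assertion follows.

(a) Modulo $p^n$, every $x_\ell(w)$ comes from the cohomology of the smooth model of $S_m$ over $\mathbb Z_\ell^{\rm ur}$. Its restriction to the model of the curve is a combination of Chern classes of line bundles of degree zero. By (5.3), $\kappa(\tau_\ell)(w)$ lies in the image under $R$ of the toric part. There $\mathrm{Fr}_\ell=\ell\,\mathrm{AL}$, so $e_\sigma$ kills this image.

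For $w=w_0$, Proposition 2.3 shows that the multidegree satisfies $a_0+\epsilon a_1=n_\ell\operatorname{res}\phi$. Thus, up to a unit, $u=\delta t^5(\chi(\sigma)-1)n_\ell$.

(b) The class $x_\ell(w_0)$ is a unit multiple of $\iota_{\ell'}\phi$. Apply (5.3) over the unramified quadratic extension of $\mathbb Q_{\ell'}$. Modulo $\sigma^2-1$, the element $\kappa(\mathrm{Fr}_{\ell'}^2)(w_0)$ is a Hecke multiple of the image of the Kummer class of the divisor in Proposition 2.3(c). The Kummer map is Hecke-equivariant and $e_\sigma(\sigma^2-1)=0$. By Proposition 3.1(b), the annihilator of $e_\sigma\kappa(\mathrm{Fr}_{\ell'}^2)(w_0)$ is therefore a classical ideal. ∎

## 6. The local property at $p$

We normalize the Sen operator $\theta$ so that it equals $1$ on $\mathbb Q_p(1)$. It is defined for every Banach representation on which Galois acts continuously for the operator norm [Se]. By the argument giving (5.2), this applies to $\mathcal E_\ell^\circ$, and to the analytic vectors of a fixed radius in $Q_\ell\oplus\mathsf s(P)$. After extending scalars to $C$, we treat one embedding of $O$ at a time.

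### 6.1. Differential operators

We use the following results of Pan [Pa] and Rodríguez Camargo [RC, Theorems 1.1.8–1.1.10]. On the toroidally compactified Shimura tower over $C$ there is a sheaf $\mathcal O^{\rm la}$ of locally analytic functions. It is a module over the structure sheaf of the flag variety through the Hodge–Tate period map, and it has three properties.

* Its cohomology is the space of locally analytic vectors in completed cohomology, tensored with $C$.
* It is killed by the bundle $\mathfrak n^0$ of nilradicals.
* On a basis of acyclic opens, its sections are unions of spaces $C\,\widehat\otimes\,\mathsf D$, where $\mathsf D$ is an analytic Banach representation of a cyclotomic Galois group. The derivative of this action is the horizontal action of the Hodge cocharacter, suitably normalized.

For $S$ the flag variety is $\mathbb P^1\times\mathbb P^1$, and $X'_\ell$ maps to the diagonal. Choose homogeneous coordinates $(\mathsf a_i,\mathsf b_i)$ with
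$$\mathsf e_i=\mathsf a_i\partial_{\mathsf b_i},\qquad\mathsf f_i=\mathsf b_i\partial_{\mathsf a_i},\qquad\mathsf h_i=\mathsf a_i\partial_{\mathsf a_i}-\mathsf b_i\partial_{\mathsf b_i}.$$
By the second property, $\mathcal O_S^{\rm la}$ is a module over the differential operators of bidegree zero on $(\mathbb A^2\setminus0)^2$. So the Weyl algebra in these four variables acts on the sum of the twists $\mathcal O_S^{\rm la}\otimes\mathcal O(m_1,m_2)$, and on their cohomology. Put
$$\theta_i=\tfrac12(\mathsf a_i\partial_{\mathsf a_i}+\mathsf b_i\partial_{\mathsf b_i}+1),\qquad\text{so that}\qquad\theta_i^2=\Omega_i:=\tfrac14(\mathsf h_i+1)^2+\mathsf f_i\mathsf e_i .$$
After the Tate twist by $1$, the third property reads $\theta=\theta_1+\theta_2$. On a curve it gives $\theta(\theta-1)=\Omega$.

The formula for $\theta$ also holds on relative cohomology. Indeed, the Čech complex of the cone of $\zeta^*$ is again a union of complexes $C\,\widehat\otimes\,\mathsf D^\bullet$. On classes of cocycles in $\mathsf D^\bullet$, both the horizontal operator and the Sen operator are the derivative of the Galois action. Both are continuous and $C$-linear, so they agree.

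The operators $\theta_i$ are studied systematically in [Ji, JP]. We need only the following fact.

**Lemma 6.1.** *For $\psi\in\mathcal A[\varrho]^{\rm la}$ and $\gamma\in\Gamma_{\mathbb Q}$, both $\theta_1$ and $\theta_2$ kill $\gamma\iota_\ell\psi$.*

*Proof.* Put $j=\gamma\iota_\ell$, and let Galois elements act $C$-linearly. Set
$$\Xi=\theta^3-(3\Omega_1+\Omega_2)\theta=2(\Omega_2-\Omega_1)\theta_1 .$$

Let $a$ be a locally algebraic eigenform with $\delta_Lt_La\neq0$. By Lemma 4.1, $j(a)$ lies in a sum of copies of $W_a$. The restriction of $W_a$ to $\Gamma_L$ is a tensor product. By the known Hodge–Tate weights of $\rho_a$, its Sen operator is $Y_1\otimes1+1\otimes Y_2$, with $Y_i$ traceless and $Y_i^2=\Omega_i$. On this representation, therefore,
$$\Xi=(\Omega_2-\Omega_1)\,\Pi(\theta),\qquad\text{where }\ \Pi(A\otimes B)=\operatorname{tr}(B)\,A\otimes1 .$$

Expanding in dual bases, we can write $\delta_L^2\Pi(Y)=\sum b_{rs}\gamma_rY\gamma_s$. The $b_{rs}$ are universal polynomials in the entries of the Gram matrix and in the traces of the maps $Y\mapsto\gamma_r\Pi(Y)\gamma_s$. These traces are products of traces of $\rho_a$ and values of $\chi^{-1}$. So the $b_{rs}$ come from elements of $\mathbb T_L$ independent of $a$. Consequently
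$$\Xi\,j(\delta_L^3t_La)=\sum_{r,s}\gamma_r\,\theta\,\gamma_s\,j\big((\Omega_2-\Omega_1)\,b_{rs}\delta_Lt_La\big)$$
for all locally algebraic $a$. By density it holds on $\mathcal A^{\rm la}$.

The operator $\Omega_2-\Omega_1$ is surjective on $\mathcal A^{\rm la}$, since its transpose on the distribution algebra of a uniform group is injective with closed image [ST]. Take $a$ with $(\Omega_2-\Omega_1)a=\psi$. The left side is then a non-zero multiple of $\theta_1j(\psi)$. The right side vanishes, because $j(\psi)$ generates a representation with finite image. So $\theta_1j(\psi)=0$, and $\theta_2=\theta-\theta_1$ kills $j(\psi)$ too. ∎

**Theorem 6.2.** *The Sen operator of $\mathcal E_\ell^\circ$ satisfies $\theta(\theta-1)=0$.*

*Proof.* Since $\Omega$ kills $\mathcal E_\ell^\circ$, it suffices to show that $\Theta=\theta(\theta-1)-\Omega$ does. On the curves $\Theta=0$, so $\Theta$ kills $Q_\ell^{\rm la}$. It remains to show that it kills one locally analytic lift of each $x=x_\ell(w)$.

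On $\mathcal O_S^{\rm la}$, Capelli's identity reads
$$\Theta=\Delta\Delta^*,\qquad\Delta=\mathsf a_1\mathsf b_2-\mathsf b_1\mathsf a_2,\qquad\Delta^*=\partial_{\mathsf a_1}\partial_{\mathsf b_2}-\partial_{\mathsf a_2}\partial_{\mathsf b_1}.$$
The section $\Delta$ vanishes on the diagonal. So multiplication by $\Delta$ maps $\mathcal O_S^{\rm la}\otimes\mathcal O(-1,-1)$ into the kernel of $\zeta^*$. Hence the endomorphism $\Theta$ of relative cohomology factors as
$$H^2(S,X'_\ell;\mathcal O^{\rm la})\to H^2(\mathcal O_S^{\rm la})\xrightarrow{\Delta^*}H^2(\mathcal O_S^{\rm la}\otimes\mathcal O(-1,-1))\xrightarrow{\Delta}H^2(S,X'_\ell;\mathcal O^{\rm la}).$$
It is therefore enough to prove $\Delta^*x=0$.

By Proposition 3.1(a) and Lemma 6.1, $x=\mathsf f_iy_i$ with $\mathsf h_iy_i=y_i$ and $\theta_iy_i=0$. Thus
$$\partial_{\mathsf b_i}x=\partial_{\mathsf a_i}\partial_{\mathsf b_i}\mathsf b_i\,y_i=\partial_{\mathsf a_i}\Big(\theta_i+\frac{1-\mathsf h_i}2\Big)y_i=0$$
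for $i=1,2$. So $\Delta^*x=0$. ∎

### 6.2. Passing to the limit

**Lemma 6.3.** *Let $\mathcal E$ be a $p$-adically complete torsion-free module with a norm-continuous action of $\Gamma_{\mathbb Q_p}$. Suppose that the ramification group $\Gamma_{\mathbb Q_p}^v$ acts trivially on $\mathcal E/p^4$. There is an integer $c$, depending only on $v$, such that for every $k$ some $\xi\in O_C[\Gamma_{\mathbb Q_p}]$ acts on $\mathcal E\,\widehat\otimes\,O_C$ as $p^{3k+c}\theta$ modulo $p^{4k}$. Moreover $p^c\theta$ is integral.*

*Proof.* Let $F$ be the field cut out by $\mathcal E/p^4$, and $\mathfrak i\subset p^4\operatorname{End}\mathcal E$ the image of the augmentation ideal of $\Gamma_F$. Put
$$\mathcal R=\mathbb Z_p+\sum_{j\ge1}p^{-3j}\mathfrak i^j+p^k\operatorname{End}\mathcal E .$$
This is an open subring of $\operatorname{End}\mathcal E$, and $\Gamma_F$ maps continuously to $1+p^3\mathcal R$.

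Apply Sen's descent in the Banach algebra $\mathcal R[1/p]$ ([Se]; the estimates are those of [BC, Propositions 3.2.6 and 4.1.1]). It changes this cocycle, by an element of $1+p\mathcal R\,\widehat\otimes\,O_C$, into a cyclotomic cocycle defined over $F(\mu_{p^n})$. Here $n$ need only be large enough for Tate's normalized traces to satisfy their usual estimates.

The different of $F(\mu_{p^n})/\mathbb Q_p(\mu_{p^n})$ has valuation at most $(v+1)p^{v+1-n}$. So $n$ can be bounded in terms of $v$. Taking the logarithm gives $p^c\theta\in\mathcal R\,\widehat\otimes\,O_C$, with $c$ depending only on $v$. Finally, $\mathcal R\subset p^{-3k}\mathbb Z_p[\Gamma_F]+p^k\operatorname{End}\mathcal E$. ∎

Say that a $\Gamma_{\mathbb Q_p}$-module is *derived modulo $p^k$* if, for some marked $\ell$, it is a subquotient of a finite sum of copies of $(\mathcal E_\ell^\circ\oplus T)/p^k$.

**Proposition 6.4.** *Let $\lambda\in H^1(\mathbb Q_p,\operatorname{Hom}(\mathsf W,T))$, with extension $\mathcal E_\lambda$. If $\mathcal E_\lambda/p^k$ is derived modulo $p^k$ for every $k$, then $\lambda\in H^1_f$.*

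*Proof.* We first bound the ramification of $\mathcal E_\ell^\circ/p^4$ independently of $\ell$. By (5.2) and Lemma 5.1, the action on $Q_\ell^\circ/p^4$ factors through that on $J_{m'}[p^4]$, with $m'$ independent of $\ell$.

Only finitely many inertial types occur at level $U'_{m'}$. So these Jacobians are semistable over one finite extension of $\mathbb Q_p$. After a further fixed extension of ramification index $p^4$, their $p^4$-torsion is finite flat. Fontaine's theorem [Fo] then bounds the different of the field it cuts out. The field of $\mathcal E_\ell^\circ/p^4$ is abelian of exponent dividing $p^4$ over the field of $(Q^\circ_\ell\oplus\mathsf W)/p^4$, so local class field theory bounds its different too. A bound on the different gives a bound on the ramification jumps.

Thus Lemma 6.3 applies to $\mathcal E_\ell^\circ\oplus T\oplus\mathcal E_\lambda$ with $c$ independent of $\ell$. Given $k$, choose $\ell$ for the exponent $7k$. The element $\xi$ of the lemma satisfies
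$$\xi(\xi-p^{3k+c})\equiv p^{6k+2c}\,\theta(\theta-1)\pmod{p^{7k}}.$$
By Theorem 6.2, the left side kills $(\mathcal E_\ell^\circ\oplus T)\otimes O_C/p^{7k}$. It lies in the group algebra, so it also kills $\mathcal E_\lambda\otimes O_C/p^{7k}$. Letting $k$ grow, we get $\theta(\theta-1)=0$ on $\mathcal E_\lambda$.

So $\mathcal E_\lambda$ is Hodge–Tate, and $\lambda$ dies in $H^1(\mathbb Q_p,V\otimes C)$, where $V=\operatorname{Hom}(W,V_pE)$. The weights of $V$ are $0$ and $1$, so this group equals $H^1(\mathbb Q_p,V\otimes B_{\rm dR}^+)$. Hence $\lambda\in H^1_g$. For summands of Tate modules of abelian varieties, $H^1_g=H^1_f$ [BK, Example 3.11]. ∎

## 7. Annihilators of Selmer groups

**Proposition 7.1.** *There is a harmless $u_0\in\mathbb T$ with $u_0I\subset\mathfrak J$.*

*Proof.* We use two known facts.

* $H^1_f(\mathbb Q,\operatorname{ad}^0V_pE)=0$ for every $p$. This is [NT] if $E$ has no complex multiplication. Otherwise $\operatorname{ad}^0$ is the sum of a quadratic character and a non-central critical twist of a weight three form, and the vanishing follows from the finiteness of class groups and [Ka, Theorem 14.2].
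* For almost all $p$, the module $E[p]$ has no non-trivial first-order deformation of determinant $\chi$ that is finite flat at $p$ and unramified outside $Np$ [DFG].

The forms defining classical ideals have finitely many inertial types at $p$. So they are all semistable over one finite extension $F/\mathbb Q_p$.

For a closed ideal $\mathfrak b$, let $Y_{\mathfrak b}$ be the $\mathbb T$-span of the translates of the function $\operatorname{tr}\bmod\mathfrak b$. If $\mathfrak b$ is classical, then $Y_{\mathfrak b}$ is a subquotient of a lattice in a representation which is semistable over $F$ with weights $0,1$. By compactness, every open ideal containing $\mathfrak J$ contains a finite intersection of classical ideals. So the same holds for all such ideals.

A non-zero tangent vector of $(\mathbb T/\mathfrak J)[1/p]$ at $I$ gives a non-trivial first-order deformation of $V_pE$. If $\mathfrak b$ is its kernel, then $Y_{\mathfrak b}$ is a lattice in two copies of this deformation. A representation all of whose finite quotients are torsion semistable with bounded weights is semistable [TL]. So the deformation gives a non-zero class in $H^1_g(\mathbb Q,\operatorname{ad}^0V_pE)$. By purity this group equals $H^1_f$, a contradiction. Hence $\mathfrak J$ and $I$ agree after localization at $I$, which gives $u_0\notin I$ with $u_0I\subset\mathfrak J$.

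For almost all $p$ we have $\mu=0$, and the finite modules $Y_{\mathfrak b}$ are finite flat. The same argument over the residue field, using the second fact, shows that $O\to\mathbb T/\mathfrak J$ is surjective. So $\mathfrak J=I$, and we take $u_0=1$. ∎

Let $y_0$ generate the rank one module of maps $y\in\operatorname{Hom}(\mathsf W,T)$ with $e_\sigma\circ y=0$ and $y\circ(\sigma-\epsilon)=0$.

We record a consequence of condition (1). The finite normal subgroup $G(H\mathcal F_p/\mathcal F_p)$ of $G(H\mathcal F_p/\mathbb Q)$ has no invariants in $W$. So the sum of its elements is central and kills $W$. Therefore, for every $O[G(\mathcal F_p/\mathbb Q)]$-module $Y$,
$$[H:\mathbb Q]\cdot H^1\big(G(H\mathcal F_p/\mathbb Q),\operatorname{Hom}(\mathsf W,Y)\big)=0.\tag{7.1}$$
The same holds with $\mathsf W\otimes Y$ in place of $\operatorname{Hom}(\mathsf W,Y)$.

**Theorem 7.2.** *There is a constant $\nu$ with the following property. Let $F'/\mathbb Q$ be finite Galois, $h\in\Gamma_{H\mathcal F_p}$ and $k\ge1$. There are a $k$-admissible prime $\ell$ with $\mathrm{Fr}_\ell=h\sigma$ on $F'$, and a class*
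$$\kappa^E\in H^1(\mathbb Q,\operatorname{Hom}(\mathsf W,T/p^k)),$$
*such that:*

* (a) *$\kappa^E$ is unramified outside $\Sigma\cup\{\ell\}$;*
* (b) *$\kappa^E(\tau_\ell)=\nu y_0$;*
* (c) *at $p$, the class $\kappa^E$ is the reduction of a class in $H^1_f(\mathbb Q_p,\operatorname{Hom}(\mathsf W,T))$.*

*Proof.* We may take the fields $F_n$ increasing. Let $n\ge k$.

**Choice of $\ell$.** Let $r_0$ be the number of classes in Proposition 4.2. Among the $n$-admissible primes, those with Frobenius $h\sigma$ on $F'$ have relative density at least $1/[F':\mathbb Q]$. So some equivalence class meets them in a set $\mathcal P$ of upper relative density at least $1/(r_0[F':\mathbb Q])$. Choose $\ell\in\mathcal P$. Let $\kappa$ be the cocycle of Proposition 5.3, with values in $\operatorname{Hom}(\mathsf W,\mathcal N)$, where $\mathcal N=R(Q^\circ_\ell)$.

**The values of $\kappa$.** Let $j\in\mathfrak J$. For $\gamma\in\Gamma_{HF_n}$, the cocycle relation gives
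$$e_\sigma\,\kappa\big((\gamma\sigma)^2\big)(w_0)=2e_\sigma\big(\kappa(\gamma)+\kappa(\sigma)\big)(w_0).$$
By Proposition 5.3(b), the homomorphism $\gamma\mapsto2je_\sigma\kappa(\gamma)(w_0)$ takes a single value on those $\gamma$ for which $\gamma\sigma$ is a Frobenius of a prime in $\mathcal P\setminus\{\ell\}$. By Chebotarev's theorem, the fibre over this value has measure at least $1/(r_0[F':\mathbb Q])$. So the image has at most $r_0[F':\mathbb Q]$ elements, and it is killed by a power $p^c$ independent of $n$.

Conjugating $\gamma$ by $\Gamma_{\mathcal F_p}$, and increasing $c$, we may replace $w_0$ by any $w\in\mathsf W$. The $\mathbb T$-span of all the $\kappa(\gamma)(w)$ is Galois stable. Apply the second identity of (2.1) to $e_\sigma$, whose trace is $\epsilon(1-\chi(\sigma))$. Increasing $c$ again, we get
$$p^c\,\delta\,\mathfrak J\,\kappa(\Gamma_{HF_n})=0 .$$
The exponent $c$ depends on $F'$, but we can remove it. Take $n=k+c$, and replace $\mathcal N$ by its image in $\operatorname{Maps}(G(F_n/\mathbb Q),M_n/p^k)$. Since $M_n$ is free over $\Lambda_n$, Proposition 7.1 now gives
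$$I\,u_0\,\delta\,\kappa(\Gamma_{HF_n})=0 .$$
Apply (7.1) to $Y=\mathcal N/\mathcal N[I]$. It shows that $[H:\mathbb Q]\,t_Eu_0\delta\kappa$ comes from a class $\kappa'\in H^1(\mathbb Q,\operatorname{Hom}(\mathsf W,\mathcal N[I]))$ unramified outside $\Sigma\cup\{\ell\}$.

**Projection to $E$.** For $y\in\mathcal N[I]$ put
$$\operatorname{pr}(y)=\sum_r y(\gamma_r)(d_0)\,\gamma_r^*\ \in\operatorname{End}(T)/p^k\cong(T/p^k)^2,$$
where Galois acts on the target by left multiplication. By (2.1), $\operatorname{tr}(\gamma\operatorname{pr}(y))=\delta\,y(\gamma)(d_0)$ for all $\gamma$. It follows that $\delta\operatorname{pr}$ is Galois-equivariant.

Let $\kappa^1,\kappa^2$ be the two components of $\delta\operatorname{pr}(\kappa')$. By Proposition 5.3(a), $e_\sigma\circ\kappa^i(\tau_\ell)=0$. Frobenius acts on $\kappa^i(\tau_\ell)$ by $\ell$, so also $\kappa^i(\tau_\ell)\circ(\sigma-\epsilon)=0$. Hence a constant multiple of $\kappa^i(\tau_\ell)$ lies in $Oy_0$.

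By Propositions 5.3(a) and 3.1(c), the trace of $\delta\operatorname{pr}(\kappa')(\tau_\ell)(w_0)$ is a constant. So some $O$-linear combination $\kappa^E$ of $\kappa^1,\kappa^2$ satisfies (a) and (b). The constant $\nu$ is independent of $F'$, $h$ and $k$.

**The condition at $p$.** The extension of $\kappa^E$ was obtained from $\mathcal E_\ell^\circ/p^k$ by push-outs and by passing to a submodule. So it is derived modulo $p^k$. The construction commutes with reduction, so for every $j\le k$ its reduction is derived modulo $p^j$.

Carry out the construction for all exponents $k'\ge k$. The local cohomology groups with finite coefficients are finite. So along a subsequence, the localizations at $p$ converge to a class $\lambda\in H^1(\mathbb Q_p,\operatorname{Hom}(\mathsf W,T))$. By Proposition 6.4, $\lambda\in H^1_f$. The reduction modulo $p^k$ of a late term of the subsequence satisfies (a), (b) and (c). ∎

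## 8. On the equivariant BSD-conjecture

**Lemma 8.1.** *For almost all $p$, we have $L\not\subset\mathcal F_p$ and $p$ is accessible.*

*Proof.* For $p\nmid[H:\mathbb Q]$ we have $H\cap\mathcal F_p=H\cap\mathbb Q(E[p])$. For large $p$, the group $G(\mathcal K(E[p])/\mathcal K)$ is generated by inertia groups above $p$, by Serre's open image theorem or the theory of complex multiplication. Since $H$ is then unramified at $p$, we get $H\cap\mathcal F_p\subset\mathcal K$. Both claims follow, because $L\subset H$ is real. ∎

**Theorem 8.2.** *Let $p$ be accessible and $A=\mathsf W\otimes E[p^\infty]$. The Selmer group $H^1_f(\mathbb Q,A)$ is killed by a constant. So it is finite, and it is zero for almost all $p$.*

*Proof.* For $v\nmid p$ we have $H^1_f(\mathbb Q_v,A)=0$. So, for $k$ large, a Selmer class lifts to $s\in H^1(\mathbb Q,A[p^k])$ which is unramified outside $\Sigma$, trivial at the primes of $\Sigma\setminus\{p\}$, and at $p$ the reduction of a class in $H^1_f(\mathbb Q_p,\mathsf W\otimes T)$.

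Let $F'$ be a finite Galois extension through which a cocycle for $s$ factors. For $h\in\Gamma_{H\mathcal F_p}$, take $\ell$ and $\kappa^E$ from Theorem 7.2. The local Tate pairings of $s$ with $\kappa^E$ vanish at all finite places other than $\ell$, and the pairing at infinity is killed by $2$. Global reciprocity gives
$$2\nu\,\langle s(h\sigma),y_0\rangle=0 .$$
Comparing with $h=1$, we find $2\nu\langle s(h),y_0\rangle=0$ for all $h$.

The set $s(\Gamma_{H\mathcal F_p})$ is Galois stable. By condition (1) and the choice of $\delta$, the module $O[\Gamma_{\mathbb Q}]y_0$ contains a constant multiple of $\operatorname{Hom}(\mathsf W,T)$. So a constant multiple of $s$ vanishes on $\Gamma_{H\mathcal F_p}$. By (7.1), a further constant multiple is zero. ∎

*Proof of Theorem A.* Theorem 8.2 holds for every embedding of the coefficient field in $C$. By restriction and corestriction, $H^1_f(\mathbb Q,A)$ and the $\mathsf W$-part of $\operatorname{Sel}_{p^\infty}(E/H)$ differ by groups killed by $[H:\mathbb Q]$. The three assertions now follow from Lemma 8.1 and the descent sequence
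$$0\to E(H)\otimes\mathbb Q_p/\mathbb Z_p\to\operatorname{Sel}_{p^\infty}(E/H)\to\operatorname{Sha}(E/H)[p^\infty]\to0 .\qquad∎$$

### 8.1. Rational elliptic curves over quintic fields

*Proof of Corollary 1.2.* The field $L$ is real. By [Fn, §4], there is $\varrho$ as in Section 1.1 with $W\cong\operatorname{Ind}_K^{\mathbb Q}\mathbf 1-\mathbf 1$. This representation is irreducible on $A_5$, hence on $\Gamma_{L\mathcal K}$.

By the Artin formalism, the hypothesis on analytic ranks says that $L(E,W,1)\ne0$. Moreover, $\operatorname{Sha}(E/K)$ and $\operatorname{Sha}(E/\mathbb Q)\oplus\operatorname{Sha}(E,W)$ agree up to finite groups killed by a power of $120$. The first assertions follow from Theorem A.

It remains to check that every $p$ is accessible under the additional hypothesis. If $L\not\subset\mathcal F_p$, then $H\cap\mathcal F_p=\mathbb Q$ and $p$ is accessible. This is the case whenever $L$ ramifies at a prime not dividing $Np$.

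The only remaining possibility is that $p>5$ is a prime of good ordinary reduction which ramifies in $L$. By Dickson's theorem, $S_5$ is not a quotient of a subgroup of $\mathrm{GL}_2(\mathbb F_p)$. So $H\not\subset L\mathcal F_p$, which gives (1). A lift of a generator of tame inertia at $p$ is non-trivial on $L$. Its eigenvalues on $E[p]$ are $1$ and a generator of $\mathbb F_p^\times$, which gives (2).

The last assertion of the corollary follows from the finiteness of $\operatorname{Sha}(E/\mathbb Q)$ in analytic rank at most one [GZ, Ko]. ∎
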